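\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\elimsup}{ess\,lim\,sup}
\DeclareMathOperator*{\eliminf}{ess\,lim\,inf}
\allowdisplaybreaks

\title{Viscosity Solutions for Renormalised Bellman--Isaacs Equations:\\
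the Case of the $P(\Phi)_2$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dynamic programming equation of a singular stochastic PDE is
well posed in the viscosity sense. The state follows the $P(\Phi)_2$ stochastic
quantisation equation on the torus. The controls act on the coupling constants,
on an external force and on an additional, possibly degenerate, noise. The
resulting Bellman--Isaacs equation is fully nonlinear and need not be convex. It
contains Wick powers of the state, which exist only almost everywhere for the
Gaussian free field and are not locally bounded. We establish comparison,
existence and uniqueness, and show that the renormalised Galerkin approximations
converge uniformly on bounded sets. With a single controller, the solution is
the value function of the controlled singular equation. The main tool is a
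smooth gauge function, obtained by Gaussian averaging, whose generator dominates
all the Wick powers in the equation.
\end{abstract}

\section{Introduction}

By the renormalised Bellman--Isaacs equation we mean the second-order equation
\begin{equation}\label{HJB}
\lambda u=L_0u+\inf_{\alpha}\sup_{\beta}\Big\{\Big\la b^{\alpha\beta}(x)
-\sum_{m=1}^d a_m^{\alpha\beta}\,\wick{x^m},Du\Big\ra
+\frac12\sum_{k\ge1}D^2u\big(\sigma_k^{\alpha\beta}(x),\sigma_k^{\alpha\beta}(x)\big)
+f^{\alpha\beta}(x)\Big\}.
\end{equation}
The variable $x$ is a distribution on the two-dimensional torus, $\lambda>0$, and
\[
L_0u=\Tr D^2u-\la Ax,Du\ra,\qquad A=1-\Delta,
\]
with the trace taken in $L^2(\T^2)$. The degree $d\ge3$ is odd, $a_d>0$, and
$\wick{x^m}$ is the $m$-th Wick power relative to the Gaussian free field
$\mu=\mathcal N(0,A^{-1})$. Formally, \eqref{HJB} describes the value of a game
with payoff $\E\int_0^\infty e^{-\lambda t}f(X_t)\,dt$ and state equation
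\begin{equation}\label{SPDE}
dX=\Big(-AX-\sum_{m=1}^d a_m\,\wick{X^m}+b(X)\Big)dt
+\sum_{k\ge1}\sigma_k(X)\,dB^k+\sqrt2\,dW.
\end{equation}
Here $\dot W$ is space-time white noise, the $B^k$ are Brownian motions
independent of $W$ and of each other, and the controls are omitted from the
notation. The choice $d=3$, $b=\sigma=0$ gives the dynamical $\Phi^4_2$ model.

What sets \eqref{HJB} apart is the nature of its drift. The Wick powers are
limits of polynomials with diverging coefficients and are defined only
$\mu$-almost everywhere. Moreover, adding $R\cos(k\,\cdot)$ to $x$, with $k$
large, hardly moves $x$ in any space of negative regularity, but it raises the
spatial mean of $\wick{x^2}$ by almost $R^2/2$. Thus the coefficients are
unbounded on every ball, and for a typical smooth test function the viscosity
inequalities carry no information.

Without controls, \eqref{SPDE} is well understood. Weak solutions were built by
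Dirichlet forms in \cite{AR}, and strong solutions by Da Prato and Debussche
\cite{DD03}. Global estimates are proved in \cite{MW,TW}, and the two
constructions are related in \cite{RZZ}.

Viscosity solutions for equations with unbounded terms in Hilbert space were
developed in \cite{CL,I,S}, and \cite{FGS} gives a full account. The theory
reaches nonlinearities as strong as that of the two-dimensional Navier--Stokes
equations with trace class noise \cite{GSS}; for recent developments see
\cite{TZ,F}. In these works the drift is an honest function on a linear
subspace of the state space. Semilinear equations, in which the diffusion is
not controlled, can also be treated by smoothing properties of the transition
semigroup \cite{DD00}, or in $L^2$ of an invariant measure \cite{GG}. The
singular Bellman equations of \cite{ZZZ,BPSV} are of another kind: they have
distributional coefficients, but their state space is finite-dimensional. To our
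knowledge, the problem of proving a viscosity comparison theorem has remained
open for every stochastic PDE whose drift needs an infinite renormalisation.

We solve this problem for \eqref{HJB}. The notion of solution is that of
Caffarelli, Crandall, Kocan and \'Swi\k{e}ch \cite{CCKS} for equations with
measurable ingredients, with $\mu$ in place of Lebesgue measure. Test functions
are $C^2$ functions in the domain of $L_0$, and at a contact point one takes
essential limits of the equation. As in \cite{CL,S}, semicontinuity refers to a
weak topology. We prove that \eqref{HJB} has exactly one bounded solution on a
Besov space $E$ of slightly negative regularity. This solution is determined at
every point of $E$, including the points where the drift does not exist.

The proof has to overcome two obstacles. The first is to produce test functions
for which the essential limits are informative. We take a function that measures
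the size of the Wick powers and their speed of convergence, and we average it
along the Ornstein--Uhlenbeck process generated by $L_0$. The function is
infinite on a dense set, but its average $V$ is of class $C^2$ on all of $E$, and
$L_0V$ contains the original function with a negative sign. The device of making
a norm into a smooth gauge function by a Gaussian average and an average in time
is used by Cosso and Russo \cite[Section 3]{CR} for the supremum norm on paths.
Test functions that supply dissipation are familiar from \cite{I,GSS,FK}.

The second obstacle is that $V$ does not see the sign of $a_d$, so it cannot
control large fields. We therefore penalise by $V(x-y)+G(y)$, where $G$ is an
energy, and optimise over a trigonometric polynomial $y$. The first-order
condition in $y$ transfers the nonlinear drift from $V$ to $G$, where it has a
good sign. This is the decomposition of \cite{DD03}, carried out on test
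functions. Afterwards we maximise over the high frequencies, following Lions
\cite{L}, and the finite-dimensional Crandall--Ishii lemma completes the argument.
All estimates are uniform in the ultraviolet cutoff, so they also give existence.
The method uses that the Wick powers are functions of the field at a fixed time;
we do not treat more singular models such as $\Phi^4_3$.

Section \ref{S:Wick} contains the estimates on Wick powers and Section
\ref{S:Gauge} the gauge functions; their proofs are in Appendices \ref{AppA} and
\ref{AppB}. In Section \ref{S:Visc} we define viscosity solutions and prove
existence (Theorem \ref{T:Ex}), comparison (Theorem \ref{T:Comp}) and uniqueness
(Corollary \ref{C:Uniq}). Section \ref{S:Control} identifies the solution with
the value function (Theorem \ref{T:Value}).

\section{Function spaces and Wick powers}\label{S:Wick}

\subsection{The state space}

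Fix an odd integer $d\ge3$ and an even integer $q\ge40d^2$, and put
\[
\kappa:=2/q\le\frac1{20d^2},\qquad s:=1-3\kappa.
\]
The torus $\T^2=(\R/2\pi\mathbb Z)^2$ carries its normalised Lebesgue measure,
and $\la\cdot,\cdot\ra$ denotes the real $L^2$ product and the dualities that
extend it. Let $\D=\{1,2,4,\dots\}$ and $\Db=\D\cup\{\infty\}$. The letter $n$
always denotes an element of $\D$, and $N$ an element of $\Db$. Let $\Pi_n$ be
the projection on the Fourier modes $|k|_\infty\le n$. Set $\Pi_{1/2}=0$,
$\Pi_\infty=\mathrm{Id}$ and $\Delta_n=\Pi_n-\Pi_{n/2}$.

For $\gamma\in\R$, let $B^\gamma$ and $H^\gamma$ be the spaces with norms
\[
\|x\|_\gamma:=\Big(\sum_{n\in\D}n^{\gamma q}\|\Delta_nx\|_{L^q}^q\Big)^{1/q},
\qquad \|x\|_{H^\gamma}:=\la A^\gamma x,x\ra^{1/2}.
\]
The $\Pi_n$ are contractions for these norms. They are uniformly bounded on
$L^q$, so $B^\gamma$ is the Besov space $B^\gamma_{q,q}$. We write
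\[
E:=B^{-2\kappa},\qquad E_N:=\Pi_NE,\qquad \|x\|:=\|x\|_{-2\kappa},\qquad
|x|:=\|x\|_{H^{-1/2}}.
\]
The space $E$ is separable and reflexive. A function $\varphi$ on $E_n$ is
identified with the cylinder function $\varphi\circ\Pi_n$ on $E$; the same goes
for linear and bilinear forms. From the definitions,
\begin{equation}\label{tails}
\|(1-\Pi_n)x\|\le n^{-\kappa}\|x\|_{-\kappa},\qquad |x|\le C\|x\|,\qquad
|(1-\Pi_n)x|\le Cn^{-1/4}\|x\|.
\end{equation}
In particular, weakly convergent sequences in $E$ converge for $|\cdot|$.

We use the following standard facts (see \cite[Chapter 2]{BCD} and \cite{MW}),
in which $\mathcal C^\gamma=B^\gamma_{\infty,\infty}$:
\begin{gather}
H^{\gamma+1-\kappa}\subset B^\gamma\subset\mathcal C^{\gamma-\kappa},\label{emb}\\
\|yz\|_{-\kappa}\le C\|y\|_{3\kappa}\|z\|_{-\kappa},\qquad
\|yz\|_{H^{-3\kappa}}\le C\|y\|_{H^{4\kappa}}\|z\|_{-\kappa},\label{prod}\\
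e^{-Ctn^2}\|\Delta_nx\|_{L^q}\le\|e^{-tA}\Delta_nx\|_{L^q}
\le Ce^{-ctn^2}\|\Delta_nx\|_{L^q}.\label{heat}
\end{gather}
Unless stated otherwise, the positive constants $c,C$ depend only on
$d,q,\lambda$ and the constant $K$ below. They never depend on the cutoffs.

\subsection{The renormalised drift}

Let $c_n=\sum_{|k|_\infty\le n}(1+|k|^2)^{-1}$, and let $H_m(\cdot\,;c_n)$ be the
monic Hermite polynomial of degree $m$ and variance $c_n$. Put
$w_n^m(x):=H_m(\Pi_nx;c_n)$. Then
\begin{equation}\label{binom}
w_n^m(z+y)=\sum_{j=0}^m\binom mj(\Pi_ny)^{m-j}w_n^j(z).
\end{equation}
With $w^m_{1/2}=0$, define the increments $I_n^m:=w_n^m-w_{n/2}^m$ and
\[
\rho_N(x):=1+\sum_{m=1}^d\sup_{n\le N}n^{\kappa/4}\|I_n^m(x)\|_{-\kappa},\qquad
\tilde\rho(x):=1+\sum_{m=1}^d\sup_{n}n^{\kappa/2}\|I_n^m(x)\|_{-\kappa}.
\]
If $\rho_\infty(x)<\infty$, the limit $w_\infty^m(x)=\wick{x^m}:=\lim_nw_n^m(x)$
exists in $B^{-\kappa}$ for $m\le d$. Given $K\ge1$ and real numbers with
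\begin{equation}\label{coupling}
|a_m|\le K\quad(1\le m\le d),\qquad a_d\ge1/K,
\end{equation}
we set $P_N:=\sum_{m=1}^da_mw_N^m$. Summing a geometric series gives, for $n\le N$,
\begin{equation}\label{rho}
\|w_N^m(x)\|_{-\kappa}\le C\rho_N(x),\qquad
\|P_N(x)-P_n(x)\|_{-\kappa}\le Cn^{-\kappa/4}\rho_N(x).
\end{equation}
Note also that $P_n(x)=P_n(\Pi_nx)$ and $\rho_n(\Pi_nx)=\rho_n(x)\le\rho_N(x)$.

\begin{lem}\label{L:Wick}\leavevmode
\begin{enumerate}[\upshape 1)]
\item $\tilde\rho\in L^r(\mu)$ for every $r<\infty$. In particular $\mu(B^{-\kappa})=1$.
\item $\rho_N(z+y)\le C\rho_N(z)(1+\|y\|_{4\kappa})^d$, and the same holds for $\tilde\rho$.
\item For $\xi,\xi'\in E_n$,
\[
|P_n(\xi)-P_n(\xi')|\le C\big(\rho_n(\xi)+\rho_n(\xi')\big)^d\|\xi-\xi'\|_{H^{1/2}}.
\]
\end{enumerate}
\end{lem}

The sign of $a_d$ enters through an energy estimate of the type used in
\cite{MW,TW}. For $y\in E_n$ let
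\[
G(y):=\frac12\|y\|_{H^s}^2+\frac1{d+1}\int_{\T^2}y^{d+1},\qquad
\cD(y):=1+\|y\|_{H^{1+s}}^2+\|y^d\|_{L^2}^2.
\]
The $L^2$ gradient of $G$ on $E_n$ is $DG(y)=A^sy+\Pi_n(y^d)$.

\begin{lem}\label{L:Energy}
For every $R>0$ there are $n(R)$ and $C_R$ with the following property. If
$n(R)\le n\le N$, $y\in E_n$, $\|y\|_{H^s}\le R$ and $\rho_N(z)<\infty$, then
\begin{align}
\la Ay+P_N(z+y),DG(y)\ra&\ge c\,\cD(y)-C\rho_N(z)^{4d},\label{en1}\\
\rho_N(z+y)^{2d}&\le C_R\big(\rho_N(z)^{4d}+\cD(y)\big).\label{en2}
\end{align}
The constants $c,C$ do not depend on $R$.
\end{lem}

Both lemmas are proved in Appendix \ref{AppA}.

\section{Smooth gauge functions on $E$}\label{S:Gauge}

The Ornstein--Uhlenbeck semigroup is
\[
T_th(z)=\E\,h(e^{-tA}z+\zeta_t),\qquad
\zeta_t\sim\mathcal N\big(0,A^{-1}(1-e^{-2tA})\big).
\]
It is a contraction on every $L^r(\mu)$ and is symmetric on $L^2(\mu)$. From now
on $L_0$ denotes its self-adjoint generator in $L^2(\mu)$. We write $\mu_N$ for
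the image of $\mu$ under $\Pi_N$; its support is $E_N$.

\begin{defn}
We denote by $\cT_N$ the space of functions $\varphi\in C^2(E_N)$, in the
Fr\'echet sense, such that $\varphi,D\varphi,D^2\varphi$ grow at most
polynomially and $\varphi\circ\Pi_N$ belongs to the domain of $L_0$.
\end{defn}

For finite $N$ the last requirement is automatic, and
$L_0\varphi=\Tr D^2\varphi-\la Ax,D\varphi\ra$. The resolvent
$\cR:=\int_0^\infty e^{-\lambda t/2}T_t\,dt$ maps $\cT_n$ into itself, and
\begin{equation}\label{res}
L_0\cR h=\tfrac\lambda2\cR h-h,\qquad h\in\cT_n.
\end{equation}
We apply it to the following elements of $\cT_n$:
\[
g_n(z):=n^{-2}\|\Delta_nz\|_{L^q}^q,\qquad
h_n(z):=\sum_{m=1}^d\big(n^{\kappa/4}\|I_n^m(z)\|_{-\kappa}\big)^{5d}.
\]
Put $\psi_n:=\cR g_n-\cR g_n(0)$ and
\[
\Psi_N:=\sum_{n\le N}\psi_n,\qquad \Theta_N:=\sum_{n\le N}\cR h_n,\qquad
V_N:=\Psi_N+\Theta_N.
\]
The function $\Psi_N$ serves to localise in $E$, while $\Theta_N$ controls the
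Wick powers.

\begin{prop}\label{P:Gauge}
For every $N\in\Db$ the following properties hold.
\begin{enumerate}[\upshape 1)]
\item $\Psi_N$ and $\Theta_N$ are nonnegative, weakly lower semicontinuous and of
class $C^2$ on $E_N$. They are bounded by $C(1+\|z\|)^q$, and their first two
derivatives are bounded by $C(1+\|z\|)^{q-1}$.
\item $\Psi_N(0)=0$ and $\Psi_N(z)\ge c_*\|z\|^q$ on $E_N$, with $c_*>0$
independent of $N$.
\item If $y\in E_N$ is a trigonometric polynomial, then $\Psi_N(\cdot-y)$ and
$\Theta_N(\cdot-y)$ belong to $\cT_N$. For $\mu_N$-a.e.\ $x$, with $z=x-y$,
\begin{align*}
L_0[\Psi_N(\cdot-y)](x)&\le\tfrac\lambda2\Psi_N(z)+C-\la Ay,D\Psi_N(z)\ra,\\
L_0[\Theta_N(\cdot-y)](x)&\le\tfrac\lambda2\Theta_N(z)+C-\la Ay,D\Theta_N(z)\ra
-c\,\rho_N(z)^{5d}.
\end{align*}
\end{enumerate}
\end{prop}

Items 1) and 2) and Young's inequality give
\begin{equation}\label{sublin}
K\|DV_N(z)\|+K\|D^2V_N(z)\|\le\tfrac\lambda2V_N(z)+C,\qquad z\in E_N,
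\end{equation}
where the norms are those of linear and bilinear forms on $E$. For the existence
proof we also need a cutoff on the high frequencies.

\begin{lem}\label{L:Cutoff}
Let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$. For $N\in\D$ set
$\chi_N(x):=\chi(\Psi_\infty(x-\Pi_Nx))$. Then $\chi_N$ is in the domain of
$L_0$. As $N\to\infty$, $\chi_N\to1$ and $L_0\chi_N\to0$ in $L^2(\mu)$.
\end{lem}

Proposition \ref{P:Gauge} and Lemma \ref{L:Cutoff} are proved in Appendix \ref{AppB}.

\section{Viscosity solutions of the renormalised equation}\label{S:Visc}

\subsection{Viscosity solutions}

The controls $\alpha,\beta$ range over arbitrary nonempty sets. We drop them from
the notation when an estimate is uniform in them. The following assumption is in
force from now on.

\medskip
\noindent\textbf{(A)} \emph{There are $K\ge1$ and a bounded modulus of continuity
$\omega$ such that, for all $\alpha,\beta$, the numbers $a_m$ satisfy
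\eqref{coupling}, and the maps $b,\sigma_k\colon E\to B^{-\kappa}$ and
$f\colon E\to\R$ satisfy}
\begin{gather*}
\|b(x)\|_{-\kappa}+\sum_k\|\sigma_k(x)\|_{-\kappa}^2+|f(x)|\le K,\qquad
|f(x)-f(x')|\le\omega(|x-x'|),\\
|b(x)-b(x')|+\Big(\sum_k|\sigma_k(x)-\sigma_k(x')|^2\Big)^{1/2}\le K|x-x'|.
\end{gather*}

For a bounded linear form $p$ and a bounded symmetric bilinear form $S$ on $E$, set
\[
F_N(x,p,S):=\inf_\alpha\sup_\beta\Big\{\la b^{\alpha\beta}(x)-P_N^{\alpha\beta}(x),p\ra
+\frac12\sum_kS\big(\sigma_k^{\alpha\beta}(x),\sigma_k^{\alpha\beta}(x)\big)
+f^{\alpha\beta}(x)\Big\},
\]
and write $F_N[\varphi](x):=F_N(x,D\varphi(x),D^2\varphi(x))$. We consider the equations
\begin{equation}\label{EN}
\lambda u=L_0u+F_N[u]\qquad\text{on }E_N.
\end{equation}
For $N=\infty$ this is \eqref{HJB}. For finite $N$ it is the renormalised
Galerkin approximation of \eqref{HJB}.

\begin{defn}\label{D:Visc}
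A bounded, weakly sequentially upper semicontinuous function $u\colon E_N\to\R$
is a \textbf{viscosity subsolution} of \eqref{EN} if, whenever $\varphi\in\cT_N$
and $u-\varphi$ has a local maximum at $\hat x$,
\[
\lambda u(\hat x)\le\elimsup_{x\to\hat x}\big(L_0\varphi+F_N[\varphi]\big)(x).
\]
A bounded, weakly sequentially lower semicontinuous function $u$ is a
\textbf{viscosity supersolution} if, whenever $\varphi\in\cT_N$ and $u-\varphi$
has a local minimum at $\hat x$,
\[
\lambda u(\hat x)\ge\eliminf_{x\to\hat x}\big(L_0\varphi+F_N[\varphi]\big)(x).
\]
A \textbf{viscosity solution} is a function with both properties. Local extrema
and limits refer to the norm of $E$, and essential limits to the measure $\mu_N$.
\end{defn}

If $w$ is a supersolution, then $-w$ is a subsolution of the equation in which
$\inf$ and $\sup$ are interchanged and $f$ is replaced by $-f$. Our arguments
apply to both orders, so it is enough to discuss subsolutions.

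For finite $N$, Definition \ref{D:Visc} is the usual one. The drift and the
diffusion are then locally Lipschitz, uniformly in the controls, and
$\la P_N(x),x\ra$ is bounded below on $E_N$. The classical comparison argument
\cite{CIL}, with a small multiple of $\|x\|_{L^2}^2$ as penalty at infinity,
therefore applies. The constants $\mp K/\lambda$ are a subsolution and a
supersolution. By Perron's method, \eqref{EN} has a unique viscosity solution
$u_N$, and $|u_N|\le K/\lambda$.

\subsection{An estimate uniform in the cutoff}

We first turn a subsolution at any level $N$ into an approximate subsolution at a
fixed finite level $n$. We denote by $|\cdot|_*$ the norm of a linear or bilinear
form on $(E_n,|\cdot|)$.

\begin{lem}\label{L:Red}
There is a constant $C_0$ such that, for all $M>0$ and $\delta\in(0,1]$, one can
find $c_\delta>0$, $n_\delta\in\D$ and numbers $e_\delta(n)\to0$ $(n\to\infty)$
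with the following property. Let $n_\delta\le n\le N$, let $u$ be a subsolution
of \eqref{EN} with $|u|\le M$, and define on $E_n$
\begin{equation}\label{U}
U(\xi):=\sup\big\{u(x)-\delta V_N(x-y)-\delta G(y):\ x\in E_N,\ \Pi_nx=\xi,\ y\in E_n\big\}.
\end{equation}
Then $U$ is upper semicontinuous and tends to $-\infty$ at infinity. Suppose that
$\varphi\in C^2(E_n)$, that $U-\varphi$ has a local maximum at $\xi$, and that
$U(\xi)>-M$. Then, with $p=D\varphi(\xi)$ and $S=D^2\varphi(\xi)$,
\begin{equation}\label{red}
\lambda U(\xi)+c_\delta\rho_n(\xi)^{2d}\le\Tr S-\la A\xi,p\ra+F_n(\xi,p,S)
+C_0\delta+e_\delta(n)\big(1+|p|_*^2+|S|_*\big).
\end{equation}
\end{lem}

\begin{proof}
We write $V,\rho,P$ for $V_N,\rho_N,P_N$. Constants with the index $\delta$ may
also depend on $M$.

\smallskip\noindent\textsc{Step I.} \emph{The contact point.}
By \eqref{emb}, $H^s\subset E$. Proposition \ref{P:Gauge} therefore shows that the
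function of $(x,y)$ in \eqref{U} has bounded superlevel sets in $E_N\times E_n$.
It is also weakly sequentially upper semicontinuous. Since $E_N$ is reflexive,
the supremum is attained, and the first two assertions follow.

Let $(\hat x,y)$ attain $U(\xi)$ and put $\hat z=\hat x-y$. As $U(\xi)>-M$, we
have $V(\hat z)+G(y)\le2M/\delta$. Hence
\begin{equation}\label{bdd}
\|\hat x\|+\|y\|_{H^s}+\|DV(\hat z)\|\le C_\delta.
\end{equation}
We take $n_\delta\ge n(C_\delta)$, so that Lemma \ref{L:Energy} applies.
Optimality in $y$ gives
\begin{equation}\label{foc}
\la\Pi_nv,DV(\hat z)\ra=\la v,DG(y)\ra,\qquad v\in E.
\end{equation}
We may assume that $\varphi$ has compact support. Then
$\Phi:=\varphi\circ\Pi_n+\delta V(\cdot-y)$ belongs to $\cT_N$, and $u-\Phi$ has a
local maximum at $\hat x$.

\smallskip\noindent\textsc{Step II.} \emph{The contribution of the penalty.}
Let $z=x-y$. By item 3) of Proposition \ref{P:Gauge} and \eqref{sublin}, for
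$\mu_N$-a.e.\ $x$,
\begin{equation}\label{split}
\big(L_0\Phi+F_N[\Phi]\big)(x)\le\big(L_0\varphi+F_N[\varphi]\big)(x)+\delta J(x),
\end{equation}
where
\[
J(x):=\lambda V(z)+C-c\rho(z)^{5d}-\inf_{\alpha,\beta}\la Ay+P^{\alpha\beta}(x),DV(z)\ra.
\]
Since $Ay\in E_n$, identity \eqref{foc} yields
\begin{align*}
\la Ay+P(x),DV(z)\ra={}&\la Ay+P(x),DG(y)\ra+\la(1-\Pi_n)P(x),DV(\hat z)\ra\\
&+\la Ay+P(x),DV(z)-DV(\hat z)\ra.
\end{align*}
By \eqref{tails}, \eqref{rho} and \eqref{bdd}, the last two terms are at most
$(C_\delta n^{-\kappa}+o(1))\rho(x)$ in absolute value. Here $o(1)\to0$ as
$x\to\hat x$, with everything else fixed. To the first term we apply \eqref{en1},
and we absorb $C\rho(z)^{4d}$ into $c\rho(z)^{5d}$ at the cost of a constant.
Using also \eqref{en2}, we find
\begin{align}
J(x)&\le\lambda V(z)+C_0-c\big(\rho(z)^{5d}+\cD(y)\big)
+(C_\delta n^{-\kappa}+o(1))\rho(x)\notag\\
&\le\lambda V(z)+C_0-c'_\delta\,\rho(x)^{2d}+(C_\delta n^{-\kappa}+o(1))\rho(x),\label{J}
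\end{align}
where $C_0$ does not depend on $\delta$ or $M$.

\smallskip\noindent\textsc{Step III.} \emph{Lowering the cutoff.}
Near $\hat x$ we have $|x-\Pi_nx|\le C_\delta n^{-1/4}$. Thus \eqref{rho} and
\textbf{(A)} give
\begin{align*}
F_N[\varphi](x)\le{}&F_n[\varphi](\Pi_nx)+Cn^{-\kappa/4}\big(\rho(x)^2+|D\varphi|_*^2\big)\\
&+C_\delta n^{-1/4}\big(|D\varphi|_*+|D^2\varphi|_*\big)+\omega(C_\delta n^{-1/4}),
\end{align*}
with the derivatives of $\varphi$ evaluated at $\Pi_nx$. Insert this bound and
\eqref{J} in \eqref{split}. Recall that $\rho\ge1$. If $n_\delta$ is large and $x$
is close to $\hat x$, the terms containing $\rho(x)$ add up to at most
\[
-\tfrac12\delta c'_\delta\,\rho(x)^{2d}\le-c_\delta\,\rho_n(\Pi_nx)^{2d},
\qquad c_\delta:=\tfrac12\delta c'_\delta.
\]
We have now bounded $L_0\Phi+F_N[\Phi]$, almost everywhere near $\hat x$, by a
continuous function. By Definition \ref{D:Visc}, its value at $\hat x$ is at least
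$\lambda u(\hat x)$. Since $U(\xi)\le u(\hat x)-\delta V(\hat z)$, this proves
\eqref{red}.
\end{proof}

\begin{prop}\label{P:Unif}
For all $M,R,\eta>0$ there are $n\in\D$ and $\Lambda>0$ with the following
property. Let $N,N'\in\Db$ be at least $n$. Let $u$ be a subsolution on $E_N$ and
$w$ a supersolution on $E_{N'}$, with $|u|,|w|\le M$. Then
\[
u(x)-w(x')\le\eta+\Lambda|x-x'|^2
\]
for all $x\in E_N$ and $x'\in E_{N'}$ with $\|x\|,\|x'\|\le R$.
\end{prop}

\begin{proof}
We use parameters $\delta,\theta,\eps,n$, which will be chosen in this order.
Let $U$ be given by \eqref{U}, and let $-U'$ be obtained in the same way from
$-w$. Then $U\le M$ and $U'\ge-M$. The function
\[
U(\xi)-U'(\xi')-\theta\log\big(1+|\xi-\xi'|^2/\eps\big)
\]
attains its maximum $\mathfrak m$ on $E_n\times E_n$. Taking $y=0$ in \eqref{U},
we see that
\begin{equation}\label{m}
u(x)-w(x')\le\mathfrak m+C\delta(1+R)^q+\frac\theta\eps|x-x'|^2.
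\end{equation}
It remains to bound $\mathfrak m$, and we may assume that it is positive.

Let $(\xi,\xi')$ be a maximum point and $h=\xi-\xi'$. Then $U(\xi)>-M$,
$U'(\xi')<M$ and $|h|^2\le\eps e^{2M/\theta}$. Put $\tau=\theta/(\eps+|h|^2)$, so
that $\tau|h|^2\le\theta$ and $\tau\le\theta/\eps$. The logarithm lies below its
tangents, so $(\xi,\xi')$ is also a maximum point of
$(\xi_1,\xi_2)\mapsto U(\xi_1)-U'(\xi_2)-\tau|\xi_1-\xi_2|^2$.

We apply the Crandall--Ishii lemma \cite[Theorem 3.2]{CIL} in the Euclidean space
$(E_n,|\cdot|)$. With $p=2\tau A^{-1/2}h$, it gives
$(p,S)\in\bar J^{2,+}U(\xi)$ and $(p,S')\in\bar J^{2,-}U'(\xi')$ such that
\[
|S|_*,|S'|_*\le6\tau,\qquad S(v,v)-S'(v',v')\le6\tau|v-v'|^2\quad(v,v'\in E_n).
\]
In particular $S\le S'$, and so $\Tr S\le\Tr S'$. Moreover
$|p|_*^2\le4\theta^2/\eps$.

Inequality \eqref{red} extends by continuity to the closed jets. We subtract from
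it the corresponding inequality for $U'$ and use item 3) of Lemma \ref{L:Wick}.
With $\varrho=\rho_n(\xi)+\rho_n(\xi')\ge2$, the result is
\begin{align*}
\lambda\mathfrak m+4^{-d}c_\delta\varrho^{2d}
&\le-2\tau\|h\|_{H^{1/2}}^2+C\tau\varrho^d\|h\|_{H^{1/2}}|h|+C\tau|h|^2\\
&\qquad+\omega(|h|)+2C_0\delta+C_{\theta,\eps}\,e_\delta(n)\\
&\le C\theta\varrho^{2d}+\omega\big(\sqrt\eps\,e^{M/\theta}\big)
+2C_0\delta+C_{\theta,\eps}\,e_\delta(n).
\end{align*}
Given $\delta$, choose $\theta$ with $C\theta\le4^{-d}c_\delta$. Then choose
$\eps$, and finally $n\ge n_\delta$, so that the second and the last term are
each at most $\delta$. We obtain $\lambda\mathfrak m\le2(C_0+1)\delta$. None of
the choices depends on $u,w,N,N'$. For $\delta$ small, \eqref{m} gives the claim
with $\Lambda=\theta/\eps$.
\end{proof}

\subsection{Existence}

\begin{thm}\label{T:Ex}
Under \textbf{(A)}, the functions $u_N\circ\Pi_N$ converge as $N\to\infty$ in
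$\D$, uniformly on bounded subsets of $E$. Their limit $u$ is a viscosity
solution of \eqref{HJB}.
\end{thm}

\begin{proof}
\textsc{Step I.} \emph{Convergence.}
Apply Proposition \ref{P:Unif} to $u_N$ and $u_{N'}$ at the points $\Pi_Nx$ and
$\Pi_{N'}x'$. With $x=x'$, \eqref{tails} shows that $u_N\circ\Pi_N$ is uniformly
Cauchy on bounded sets. With general $x,x'$, we see that the limit $u$ is
uniformly continuous for $|\cdot|$ on bounded sets. Hence $u$ is weakly
sequentially continuous, and $|u|\le K/\lambda$.

\smallskip\noindent\textsc{Step II.} \emph{Perturbing the test function.}
Suppose that $u$ is not a subsolution. Then there are $\varphi\in\cT_\infty$,
$\eta>0$ and a ball $\mathcal O$ with centre $\hat x$ and radius $4r$ such that
$u-\varphi$ is maximal on $\mathcal O$ at $\hat x$, and
\[
L_0\varphi+F_\infty[\varphi]\le\lambda u(\hat x)-3\eta\qquad\mu\text{-a.e.\ in }\mathcal O.
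\]
Shrinking $r$, we may assume that $\lambda|u-u(\hat x)|\le\eta$ on $\mathcal O$
and that the oscillation of $D^2\varphi$ on $\mathcal O$ is at most $\eta/(2K)$.

Choose a trigonometric polynomial $y$ with $\Psi_\infty(\hat x-y)<c_*r^q$. In
particular $\|\hat x-y\|<r$. For $\Lambda$ large, the function
$\Gamma:=\Lambda\Psi_\infty+\Theta_\infty$ satisfies
\begin{equation}\label{gap}
\Gamma(z)\ge\Gamma(\hat x-y)+1\qquad\text{whenever }\|z\|=r.
\end{equation}
In the rest of the proof, constants may depend on all the objects chosen so far.
Put $\Phi:=\varphi+\delta\Gamma(\cdot-y)\in\cT_\infty$. By Lemma \ref{L:Wick},
$\rho_\infty(x)\le C\rho_\infty(x-y)$. Hence Proposition \ref{P:Gauge} and
\eqref{rho} give, a.e.\ in $\mathcal O$,
\[
L_0\Phi+F_\infty[\Phi]\le\lambda u(\hat x)-3\eta+\delta\big(C\rho_\infty-c\rho_\infty^{5d}\big).
\]
The bracket is at most $C'-\rho_\infty$. We can therefore fix $\delta>0$ so small that
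\begin{equation}\label{strict}
L_0\Phi+F_\infty[\Phi]\le\lambda u(\hat x)-2\eta-\delta\rho_\infty
\qquad\mu\text{-a.e.\ in }\mathcal O,
\end{equation}
and that the oscillation of $D^2\Phi$ on $\mathcal O$ is at most $\eta/K$.

\smallskip\noindent\textsc{Step III.} \emph{Averaging over the high frequencies.}
Let $N\in\D$ be so large that $y\in E_N$. Write $x=\xi+\zeta$ with $\xi=\Pi_Nx$,
and correspondingly $\mu=\mu_N\otimes\mu^N$. In Lemma \ref{L:Cutoff}, take $\chi$
vanishing on $[c_*r^q,\infty)$. Let $m_N=\int\chi_N\,d\mu\to1$ and
$\nu_N:=m_N^{-1}\chi_N\mu^N$. This probability measure is carried by
$\{\|\zeta\|<r\}$, and $\eps_N:=\int\|\zeta\|\,d\nu_N\to0$ by \eqref{tails}. Define
\[
\Phi_N(\xi):=\int\Phi(\xi+\zeta)\,\nu_N(d\zeta),\qquad
\mathcal O_N:=\{\xi\in E_N:\|\xi-y\|<r\}.
\]
Then $\Phi_N\in\cT_N$, and $\xi+\zeta\in\mathcal O$ for
$\xi\in\overline{\mathcal O}_N$ and $\|\zeta\|<r$. From here on $o(1)$ refers to
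$N\to\infty$ and is uniform in $\xi\in\overline{\mathcal O}_N$. Clearly
$\Phi_N=\Phi+o(1)$.

Let $\phi\in C_c^\infty(E_N)$. The semigroup acts independently on $\xi$ and
$\zeta$. Thus $\phi\chi_N$ is in the domain of $L_0$, and
$L_0(\phi\chi_N)=\chi_NL_0\phi+\phi L_0\chi_N$. We integrate this identity against
$\Phi$ and use the symmetry of $L_0$. As $\phi$ is arbitrary, for a.e.\
$\xi\in\mathcal O_N$,
\begin{equation}\label{avL}
\int L_0\Phi(\xi+\zeta)\,\nu_N(d\zeta)
=L_0\Phi_N(\xi)+\frac1{m_N}\int\Phi(\xi+\zeta)L_0\chi_N(\zeta)\,\mu^N(d\zeta)
=L_0\Phi_N(\xi)+o(1).
\end{equation}
The last equality follows from Lemma \ref{L:Cutoff} and the polynomial growth of $\Phi$.

Put $\bar\rho(\xi):=\int\rho_\infty(\xi+\zeta)\,\nu_N(d\zeta)\ge1$, which is finite
a.e. We claim that
\begin{equation}\label{avF}
\int\big|F_\infty[\Phi](\xi+\zeta)-F_N[\Phi_N](\xi)\big|\,\nu_N(d\zeta)
\le\frac\eta2+o(1)\bar\rho(\xi).
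\end{equation}
Let $\bar p$ and $\bar S$ be the $\nu_N$-averages of $D\Phi(\xi+\cdot)$ and
$D^2\Phi(\xi+\cdot)$. In $F_N[\Phi_N](\xi)$ these forms act on $\Pi_NP_N(\xi)$,
$\Pi_Nb(\xi)$ and $\Pi_N\sigma_k(\xi)$. For $x=\xi+\zeta$ we have
\[
\|D\Phi(x)-\bar p\|\le C(\|\zeta\|+\eps_N),\qquad\|D^2\Phi(x)-\bar S\|\le\eta/K.
\]
The second bound accounts for the term $\eta/2$. By \eqref{tails} and \eqref{rho},
\[
\|P_\infty(x)-\Pi_NP_N(\xi)\|\le CN^{-\kappa/4}\rho_\infty(x),\qquad
\|P_N(\xi)\|\le C\rho_N(\xi)\le C\bar\rho(\xi).
\]
So the Wick terms contribute at most $C(N^{-\kappa/4}+\eps_N)\bar\rho(\xi)$.
Finally, splitting at a frequency $n\le N$ and using \textbf{(A)}, we get
\[
\|b(x)-\Pi_Nb(\xi)\|+\Big(\sum_k\|\sigma_k(x)-\Pi_N\sigma_k(\xi)\|^2\Big)^{1/2}
\le C_n|\zeta|+Cn^{-\kappa},
\]
while $|f(x)-f(\xi)|\le\omega(|\zeta|)$. The averages of these bounds tend to zero
when $N\to\infty$ and then $n\to\infty$. All the estimates are uniform in the
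controls, which proves \eqref{avF}.

\smallskip\noindent\textsc{Step IV.} \emph{Conclusion.}
Average \eqref{strict} with respect to $\nu_N$ and use \eqref{avL} and
\eqref{avF}. For $N$ large, $-\delta\bar\rho$ absorbs $o(1)\bar\rho$. Hence
\begin{equation}\label{strictN}
L_0\Phi_N+F_N[\Phi_N]\le\lambda u(\hat x)-\tfrac32\eta+o(1)
\end{equation}
a.e.\ in $\mathcal O_N$, and then everywhere in $\mathcal O_N$ by continuity.

By Step I and \eqref{gap}, $u_N-\Phi_N\le(u-\Phi)(\hat x)-\delta+o(1)$ on
$\partial\mathcal O_N$. On the other hand, $\Pi_N\hat x\in\mathcal O_N$ and
$(u_N-\Phi_N)(\Pi_N\hat x)\to(u-\Phi)(\hat x)$. For $N$ large, $u_N-\Phi_N$
therefore has a local maximum at some $\xi_N\in\mathcal O_N$. Since $u_N$ is a
subsolution, \eqref{strictN} gives
\[
\lambda u(\hat x)-\eta+o(1)\le\lambda u_N(\xi_N)\le\lambda u(\hat x)-\tfrac32\eta+o(1),
\]
which is impossible. The supersolution property follows by symmetry.
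\end{proof}

\subsection{Comparison and uniqueness}

\begin{thm}\label{T:Comp}
Assume \textbf{(A)}. If $u$ is a viscosity subsolution and $w$ is a viscosity
supersolution of \eqref{HJB}, then $u\le w$ at every point of $E$.
\end{thm}

\begin{proof}
Use Proposition \ref{P:Unif} with $N=N'=\infty$ and $x=x'$, and let $\eta\to0$.
\end{proof}

Together with Theorem \ref{T:Ex}, this gives the well-posedness of \eqref{HJB}.

\begin{cor}\label{C:Uniq}
Under \textbf{(A)}, equation \eqref{HJB} has exactly one bounded, weakly
sequentially continuous viscosity solution on $E$, namely $\lim_Nu_N\circ\Pi_N$.
\end{cor}

\section{The optimal control problem}\label{S:Control}

Suppose now that there is a single control $\alpha$, with values in a compact
metric space. Suppose also that $a_m$, $f$, $b$ and $(\sigma_k)_k$ are continuous
in $\alpha$, the last two with values in $H^{-1/2}$ and $\ell^2(H^{-1/2})$. Fix a
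filtered probability space, satisfying the usual conditions, that carries $W$ and
the $B^k$. An admissible control is a progressively measurable process $(\alpha_t)$.

A \emph{solution} of \eqref{SPDE} is an adapted $E$-valued process $X$, continuous
in $H^{-1/2}$, with two properties: $\int_0^T\rho_\infty(X_t)^{2d}dt<\infty$ a.s.\
for every $T$, and \eqref{SPDE} holds after applying any $\Pi_n$.

\begin{thm}\label{T:Value}
For every $x\in E$ and every admissible control, \eqref{SPDE} has a unique
solution $X$ with $X_0=x$. The viscosity solution of \eqref{HJB} is
\[
u(x)=\inf_{(\alpha_t)}\E\int_0^\infty e^{-\lambda t}f^{\alpha_t}(X_t)\,dt.
\]
\end{thm}

\begin{proof}
For $N\in\D$, let $X^N$ be the solution in $E_N$ of
\[
dX^N=\Pi_N\Big[\big(-AX^N-P_N(X^N)+b(X^N)\big)dt+\sum_k\sigma_k(X^N)\,dB^k+\sqrt2\,dW\Big],
\qquad X_0^N=\Pi_Nx.
\]
It does not explode, because $\|\cdot\|_{L^2}^2$ is a Lyapunov function.
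Finite-dimensional dynamic programming \cite{FS,FGS} gives
\begin{equation}\label{valN}
u_N(\Pi_Nx)=\inf_{(\alpha_t)}\E\int_0^\infty e^{-\lambda t}f^{\alpha_t}(X^N_t)\,dt.
\end{equation}
To reduce this to the case of globally Lipschitz coefficients, multiply $P_N$ by
a radial cutoff. The Lyapunov bound is preserved, so the truncated values converge
locally uniformly, and their limit solves \eqref{EN} by stability.

\smallskip\noindent\textsc{Step I.} \emph{Uniform bounds.}
Write $X^N=Z+Y$, where $\dot Y=-AY-\Pi_NP_N(X^N)$ and $Y_0=0$. The equation for $Z$
contains no Wick power. By It\^o's formula, Proposition \ref{P:Gauge} and
\eqref{sublin}, the process
\[
e^{-\lambda t}\big(V_N(Z_t)+C\big)+c\int_0^te^{-\lambda t'}\rho_N(Z_{t'})^{5d}\,dt'
\]
is a nonnegative local supermartingale. Thus
$\sup_{t\le T}\|Z_t\|+\int_0^T\rho_N(Z_t)^{5d}dt$ is bounded in probability,
uniformly in $N$ and in the control.

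Consider the event on which this quantity is at most $L$. If $N\ge n(R)$, then
\eqref{en1} with $n=N$ gives
\[
G(Y_t)+c\int_0^t\cD(Y_{t'})\,dt'\le CL
\]
for $t\le T$, as long as $\|Y\|_{H^s}$ has not exceeded $R$. If $R^2>2CL$, this
therefore holds on all of $[0,T]$. By \eqref{en2},
\begin{equation}\label{tight}
\lim_{L\to\infty}\limsup_{N\to\infty}\sup_{(\alpha_t)}
\mathbb P\Big(\sup_{t\le T}\|X^N_t\|+\int_0^T\rho_N(X_t^N)^{2d}dt>L\Big)=0.
\end{equation}

\smallskip\noindent\textsc{Step II.} \emph{Stability.}
Let $n\le N,N'\le\infty$, where $X^\infty$ stands for any solution of
\eqref{SPDE} starting from $x$. Put $h=\Pi_n(X^N-X^{N'})$ and
$\varrho=\rho_N(X^N)+\rho_{N'}(X^{N'})$. Then $h_0=0$, and the white noise cancels
in the equation for $h$. By \eqref{tails} and \eqref{rho},
$|X^N-X^{N'}|\le|h|+Cn^{-1/4}\varrho$. By \eqref{rho} and Lemma \ref{L:Wick},
\[
|P_N(X^N)-P_{N'}(X^{N'})|\le C\varrho^d\|h\|_{H^{1/2}}+Cn^{-\kappa/4}\varrho.
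\]
The term $-Ah$ contributes $-2\|h\|^2_{H^{1/2}}$ to the drift of $|h|^2$. By
Young's inequality, this drift is at most $C\varrho^{2d}(|h|^2+n^{-\kappa/2})$. Hence
\[
\exp\Big(-C\int_0^t\varrho^{2d}\Big)\big(|h_t|^2+n^{-\kappa/2}\big)
\]
is a nonnegative local supermartingale starting from $n^{-\kappa/2}$.

We apply the maximal inequality and let $n\to\infty$. For two solutions of
\eqref{SPDE} this proves uniqueness. For finite $N,N'$, together with
\eqref{tight} and \eqref{tails}, it shows that $X^N$ is Cauchy in probability in
$C([0,T];H^{-1/2})$, uniformly in the control.

\smallskip\noindent\textsc{Step III.} \emph{The limit.}
Let $X$ be the limit, and pass to an almost surely convergent subsequence. For
each $n$ we have $\rho_n(X_t)=\lim_N\rho_n(X_t^N)\le\liminf_N\rho_N(X_t^N)$. By
\eqref{tight} and Fatou's lemma, $X$ is $E$-valued and
$\int_0^T\rho_\infty(X_t)^{2d}dt<\infty$ a.s. For fixed $n$, $P_n(X^N)\to P_n(X)$
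uniformly on $[0,T]$. With \eqref{rho} and \eqref{tight}, this gives
$P_N(X^N)\to P_\infty(X)$ in $L^1(0,T;E)$, in probability. The other terms
converge by \textbf{(A)}, so $X$ solves \eqref{SPDE}.

The costs in \eqref{valN} converge uniformly in the control. The formula for $u$
now follows from Theorem \ref{T:Ex}.
\end{proof}

\appendix

\section{Estimates on Wick powers}\label{AppA}

\begin{proof}[Proof of Lemma \ref{L:Wick}]
\textsc{Step I.} \emph{Proof of item} 1). This is the usual chaos estimate; compare
\cite{DD03}. Write $\la k\ra^2=1+|k|^2$ and let $n\ge2$. Under $\mu$ the field
$I_n^m$ is stationary and lies in the $m$-th Wiener chaos. Its $k$-th Fourier
coefficient has second moment $m!\sum\prod_i\la k_i\ra^{-2}$. The sum runs over
$k_1+\dots+k_m=k$ with $n/2<\max_i|k_i|_\infty\le n$, so it is at most
\[
Cn^{-3\kappa/2}\sum_{k_1+\dots+k_m=k}\la k_1\ra^{-2+3\kappa/2}\prod_{i\ge2}\la k_i\ra^{-2}
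\le Cn^{-3\kappa/2}\la k\ra^{-2+7\kappa/4}.
\]
We have used repeatedly that
$\sum_j\la j\ra^{-2+a}\la k-j\ra^{-2+a'}\le C_{a,a'}\la k\ra^{-2+a+a'}$ for $a,a'>0$
with $a+a'<2$. For $l\in\D$, the pointwise variance of $\Delta_lI_n^m$ is thus at
most $Cn^{-3\kappa/2}l^{7\kappa/4}$. By hypercontractivity, for $r\ge q$,
\[
\big\|\,\|I_n^m\|_{-\kappa}\big\|_{L^r(\mu)}\le C_rn^{-3\kappa/4}\sum_{l\in\D}l^{-\kappa/8}.
\]
Multiply by $n^{\kappa/2}$ and sum over $n$. The term $n=1$ is a polynomial in
finitely many Gaussian variables.

\smallskip\noindent\textsc{Step II.} \emph{Proof of item} 2). By \eqref{binom},
$I_n^m(z+y)$ is a linear combination of the terms
\[
(\Pi_ny)^{m-j}I_n^j(z),\qquad
\big((\Pi_ny)^{m-j}-(\Pi_{n/2}y)^{m-j}\big)w_{n/2}^j(z),\qquad 0\le j\le m.
\]
Here $I_1^0=1$ and $I_n^0=0$ for $n\ge2$. Each nonzero term of the second kind
contains the factor $\Delta_ny$, and
$\|\Delta_ny\|_{3\kappa}\le n^{-\kappa}\|y\|_{4\kappa}$. The claim follows by
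repeated use of the first inequality in \eqref{prod}.

\smallskip\noindent\textsc{Step III.} \emph{Proof of item} 3). Let $h=\xi-\xi'$ and
$\varrho=\rho_n(\xi)+\rho_n(\xi')$. By \eqref{binom}, $P_n(\xi)-P_n(\xi')$ is a
combination of the products $h^lw_n^j(\xi')$ with $l\ge1$ and $l+j\le d$. By
\eqref{prod},
\[
|h^lw_n^j(\xi')|\le C\varrho\|h^l\|_{H^{4\kappa}}.
\]
The description of Besov norms by differences, and H\"older's inequality, give
\[
\|h^l\|_{H^{4\kappa}}\le C\|h^l\|_{B^{5\kappa}_{2,\infty}}\le C\|h\|^l_{B^{5\kappa}_{2l,\infty}}.
\]
Apply $\|v\|_{L^{2l}}^l\le\|v\|_{L^2}\|v\|_{L^\infty}^{l-1}$ to the smooth
Littlewood--Paley blocks of $h$. This bounds the right-hand side by
$C\|h\|_{H^{7l\kappa}}\|h\|_{\mathcal C^{-2\kappa}}^{l-1}$. Finally
$7l\kappa\le1/2$, and $\|h\|_{\mathcal C^{-2\kappa}}\le C\|h\|_{-\kappa}\le C\varrho$
because $h=w_n^1(\xi)-w_n^1(\xi')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Energy}]
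Write $\rho=\rho_N(z)$ and $\cD=\cD(y)$. Since $s>1-1/d$, the space $H^s$ embeds
compactly in $L^{2d}$. So $\{y^d:\|y\|_{H^s}\le R\}$ is relatively compact in
$L^2$. We choose $n(R)$ such that $\|(1-\Pi_n)y^d\|_{L^2}\le1$ on this set for
$n\ge n(R)$.

By \eqref{binom}, which passes to the limit when $N=\infty$,
\[
P_N(z+y)=a_dy^d+Q,\qquad Q=\sum_{l=0}^{d-1}y^lZ_l,\qquad\|Z_l\|_{-\kappa}\le C\rho.
\]
The operators $e^{-tA}$ are contractions on $L^{d+1}$ and $d$ is odd, so
$\la y^d,y-e^{-tA}y\ra\ge0$. It follows that $\la y^d,Ay\ra\ge0$. It also follows
that $\la y^d,A^sy\ra\ge0$, because $A^s$ is a positive multiple of
$\int_0^\infty(1-e^{-tA})t^{-1-s}dt$. Therefore
\begin{equation}\label{main}
\la Ay+a_dy^d,DG(y)\ra\ge\|y\|_{H^{1+s}}^2+a_d\|\Pi_ny^d\|_{L^2}^2\ge K^{-1}\cD-2.
\end{equation}

For $1\le l\le d$ and a translation of length $t$ by a vector $e\in\R^2$,
H\"older's inequality gives
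\[
\|y^l(\cdot+e)-y^l\|_{L^2}\le C\|y\|_{L^{2d}}^{l-1}\|y(\cdot+e)-y\|_{L^{2d}}
\le Ct^{5\kappa}\|y\|_{L^{2d}}^{l-5\kappa}\|\nabla y\|_{L^{2d}}^{5\kappa}.
\]
Also $\|\nabla y\|_{L^{2d}}\le C\|y\|_{H^{1+s}}$. Hence
$\|y^l\|_{H^{4\kappa}}\le C\cD^{\frac l{2d}+\frac{5\kappa}2}$ for $0\le l\le d$.
Using \eqref{prod} and $2s+3\kappa=1+s$, we obtain
\[
\|Q\|_{H^{-3\kappa}}\le C\rho\,\cD^{\frac12-\frac1{2d}+\frac{5\kappa}2},\qquad
\|DG(y)\|_{H^{3\kappa}}\le C\cD^{\frac12+\frac{5\kappa}2}.
\]
Since $5\kappa\le1/(4d)$, the absolute value of $\la Q,DG(y)\ra$ is at most
\[
C\rho\,\cD^{1-\frac1{4d}}\le(2K)^{-1}\cD+C\rho^{4d}.
\]
Together with \eqref{main}, this proves \eqref{en1}.

By \eqref{emb} and interpolation,
$\|y\|_{4\kappa}\le C\|y\|_{H^{s+6\kappa}}\le CR^{1-6\kappa}\cD^{3\kappa}$. Item 2)
of Lemma \ref{L:Wick} then gives
\[
\rho_N(z+y)^{2d}\le C\rho^{4d}+C(1+\|y\|_{4\kappa})^{4d^2}\le C\rho^{4d}+C_R\cD^{12d^2\kappa}.
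\]
As $12d^2\kappa\le1$, this is \eqref{en2}.
\end{proof}

\section{Construction of the gauge functions}\label{AppB}

\begin{proof}[Proof of Proposition \ref{P:Gauge}]
\textsc{Step I.} \emph{The function $\Psi_N$.}
The Gaussian field $\Delta_n\zeta_t$ is centred and stationary, and its pointwise
variance is bounded uniformly in $n$ and $t$. Let $M_j(n,t)$ be its $j$-th
pointwise moment. Since $q$ is even,
\[
\psi_n(z)=n^{-2}\sum_{j=2,4,\dots,q}\binom qj\int_0^\infty e^{-\lambda t/2}M_{q-j}(n,t)
\Big(\int_{\T^2}(e^{-tA}\Delta_nz)^j\Big)dt.
\]
All terms are nonnegative. Keep only $j=q$ and $t\le n^{-2}$. Then \eqref{heat}
gives $\psi_n(z)\ge c_*n^{-4}\|\Delta_nz\|_{L^q}^q$. As $2\kappa q=4$, item 2) follows.

By \eqref{heat} and H\"older's inequality, the symmetric $j$-linear form that
defines the part of degree $j$ of $\Psi_N$ is an absolutely convergent series. It
is bounded by
\[
C\sum_nn^{-2\kappa(q-j)}\prod_{i=1}^j\big(n^{-2\kappa}\|\Delta_nz_i\|_{L^q}\big)
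\le C\prod_{i=1}^j\|z_i\|.
\]
Thus $\Psi_N$ is a continuous polynomial of degree $q$ on $E$, with bounds
independent of $N$.

\smallskip\noindent\textsc{Step II.} \emph{The function $\Theta_N$.}
Let $\tilde\rho(Z)<\infty$. The map $v\mapsto I_n^m(Z+v)$ is a polynomial of degree
at most $d$ from $B^{4\kappa}$ to $B^{-\kappa}$. By Lemma \ref{L:Wick} it is bounded
by $Cn^{-\kappa/2}\tilde\rho(Z)(1+\|v\|_{4\kappa})^d$. Being a polynomial of
bounded degree, it has first and second derivatives that obey a bound of the
same form.

Next, $\|\cdot\|_{-\kappa}^q$ is a continuous polynomial and $5d>2$. So
$\|\cdot\|_{-\kappa}^{5d}$ is of class $C^2$ on $B^{-\kappa}$, and its $i$-th
derivative is bounded by $C\|\cdot\|_{-\kappa}^{5d-i}$. By the chain rule, the
function $v\mapsto h_n(Z+v)$ and its first two derivatives on $B^{4\kappa}$ are
bounded by
\begin{equation}\label{hn}
Cn^{-5d\kappa/4}\tilde\rho(Z)^{5d}(1+\|v\|_{4\kappa})^{5d^2}.
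\end{equation}

Let $Z_0\sim\mu$ be independent of $\zeta_t$. Then $Z_t:=e^{-tA}Z_0+\zeta_t$ has
law $\mu$, and
\[
T_th_n(z)=\E\,h_n\big(Z_t+e^{-tA}(z-Z_0)\big).
\]
By \eqref{heat}, $e^{-tA}$ maps $E$ to $B^{4\kappa}$ with norm at most
$Ct^{-3\kappa}$. Combine this with \eqref{hn}, the Cauchy--Schwarz inequality and
item 1) of Lemma \ref{L:Wick}. For $i=0,1,2$ we get
\[
\|D^iT_th_n(z)\|\le Cn^{-5d\kappa/4}(1+t^{-3\kappa})^{5d^2+2}(1+\|z\|)^{5d^2}.
\]
The singularity at $t=0$ is integrable, since $3\kappa(5d^2+2)<1$. Hence
$\sum_n\cR h_n$ converges, with two derivatives, uniformly on bounded subsets of
$E$. Its partial sums and their first two derivatives are bounded by
$C(1+\|z\|)^{5d^2}$, and $5d^2\le q-1$.

Both $\Psi_N$ and $\Theta_N$ are sums of nonnegative continuous cylinder functions,
so they are weakly lower semicontinuous. This completes item 1).

\smallskip\noindent\textsc{Step III.} \emph{Proof of item} 3).
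For a cylinder function $\phi\in\cT_n$,
\[
L_0[\phi(\cdot-y)](x)=(L_0\phi)(z)-\la Ay,D\phi(z)\ra.
\]
By \eqref{res},
\[
L_0\psi_n=\tfrac\lambda2\psi_n+\tfrac\lambda2\cR g_n(0)-g_n,\qquad
L_0\cR h_n=\tfrac\lambda2\cR h_n-h_n.
\]
Moreover $0\le\cR g_n(0)\le Cn^{-2}$ and $\sum_{n\le N}h_n\ge c\rho_N^{5d}-1$. This
proves item 3) for finite $N$.

For every $r<\infty$ we have $\|g_n\|_{L^r(\mu)}\le C_rn^{-2}$ and
$\|h_n\|_{L^r(\mu)}\le C_rn^{-5d\kappa/4}$, and $\cR$ is bounded on $L^r(\mu)$.
Thus the series of the $\psi_n$, of the $\cR h_n$, and of their images under $L_0$
converge in every $L^r(\mu)$. By the Cameron--Martin formula and H\"older's
inequality, so do their translates by $y$. The terms containing $Ay$ converge in
$L^2(\mu)$ by Steps I and II and dominated convergence. Since $L_0$ is closed,
item 3) holds for $N=\infty$ as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Cutoff}]
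The function $\psi_n$ depends only on $\Delta_nx$ and vanishes at $0$. Hence
$\chi_N=\chi(\sum_{n>N}\psi_n)$. Let $\Sigma$ be a finite partial sum of this
series. By Step III above,
$\|\Sigma\|_{L^2(\mu)}+\|L_0\Sigma\|_{L^2(\mu)}\le CN^{-2}$. We have
\[
L_0\chi(\Sigma)=\chi'(\Sigma)L_0\Sigma+\chi''(\Sigma)\|D\Sigma\|_{L^2}^2,\qquad
\int\|D\Sigma\|_{L^2}^2\,d\mu=-\int\Sigma L_0\Sigma\,d\mu\le CN^{-4}.
\]
The function $\|D\Sigma\|_{L^2}^2$ is a Gaussian polynomial of degree at most $2q$.
By hypercontractivity, its $L^2(\mu)$ norm is at most a constant times its
$L^1(\mu)$ norm. Therefore
\[
\|\chi(\Sigma)-1\|_{L^2(\mu)}+\|L_0\chi(\Sigma)\|_{L^2(\mu)}\le C_\chi N^{-2}.
\]
The graph of $L_0$ is weakly closed, so $\chi_N$ belongs to the domain of $L_0$ and
satisfies the same bound.
\end{proof}

\end{document}
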